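\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title[Arnold's minimization problem]{On Arnold's minimization problem for steady Euler flows in symmetric planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a smooth stream function with one nondegenerate critical point, we minimize the kinetic energy among its images under area-preserving diffeomorphisms. This is Arnold's Dirichlet problem, and a planar form of Grad's problem for adiabatic plasma equilibria. We show that the minimum is attained by a smooth steady Euler flow in every smooth convex domain with two axes of symmetry, for instance in every ellipse, and in a class of nonconvex domains. No smallness is assumed, and the minimizer is smooth at its stagnation point. As a consequence, these domains carry smooth steady flows with an arbitrary period function, and their groups of area-preserving diffeomorphisms contain closed geodesics.
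\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded simply connected domain with $C^\infty$ boundary. In terms of the stream function $\psi$, the stationary 2D Euler equations are
\begin{equation}\label{euler}
 u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \omega=\Delta\psi,\qquad \psi|_{\partial\Omega}=0 .
\end{equation}
They also describe a magnetostatic equilibrium with magnetic field $u$ and current $\omega$. Every solution of
\begin{equation}\label{semilinear}
 \Delta\psi=f(\psi),\qquad \psi|_{\partial\Omega}=0
\end{equation}
solves \eqref{euler}.

The group $\mathcal D_{\rm vol}(\Omega)$ of area-preserving diffeomorphisms of $\bar\Omega$ leads to two variational problems for the kinetic energy
\[
 E(\psi):=\frac12\int_\Omega|\nabla\psi|^2dx .
\]
In the first, which goes back to Kelvin, the group acts on the vorticity. In the second it acts on the stream function, and one minimizes $E$ on the orbit
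\[
 \mathcal O_{\psi_0}:=\{\psi_0\circ\eta^{-1}:\eta\in\mathcal D_{\rm vol}(\Omega)\}.
\]
Smooth critical points of either problem solve \eqref{euler}. The second is Arnold's Dirichlet problem, the planar case of his question on the least energy of a frozen-in magnetic field \cite{Arn}, \cite[Chapters II and III]{AK}. For both, the basic question is whether there is a smooth minimizer.

We call $\psi_0\in C^\infty(\bar\Omega)$ \emph{admissible} if it vanishes on $\partial\Omega$ and its only critical point in $\bar\Omega$ is a nondegenerate interior minimum. In a disc, the Dirichlet problem is solved by symmetrization.

\begin{theorem}[see \cite{AK}, Chapter III]\label{thm_disc}
If $\Omega$ is a disc and $\psi_0$ is admissible, then the radial rearrangement of $\psi_0$ belongs to $\mathcal O_{\psi_0}$ and minimizes $E$ there.
\end{theorem}

In other domains there is no explicit candidate, and a minimizing sequence might develop a vortex sheet or new stagnation points. In this paper we solve the problem for the following class of domains.

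\begin{definition}\label{def_sym}
Let $k\ge2$ and $e_j=(\cos\frac{j\pi}k,\sin\frac{j\pi}k)$ for $j=1,\dots,k$. A bounded smooth domain $\Omega\ni0$ is \emph{symmetric} if, for each $j$, every line parallel to $e_j$ that meets $\Omega$ does so in an interval with midpoint on the axis $\{x\cdot e_j=0\}$.
\end{definition}

Up to a rigid motion, every bounded smooth convex domain with at least two axes of symmetry is symmetric for some $k$. So are many nonconvex domains, such as smoothed crosses.

\begin{theorem}\label{thm_main}
Let $\Omega$ be symmetric and let $\psi_0$ be admissible. Then there is $\psi\in C^\infty(\bar\Omega)$ with the following properties.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item $\psi\in\mathcal O_{\psi_0}$, and $\psi$ minimizes $E$ on $\mathcal O_{\psi_0}$. It also minimizes $E$ among all functions in $H^1_0(\Omega)$ that are equimeasurable with $\psi_0$.
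\item $\psi$ solves \eqref{semilinear} for some $f\in C^\infty([\min\psi_0,0])$.
\item $\psi$ is invariant under reflection in each of the $k$ axes. Its only stagnation point is the origin, where $D^2\psi$ is positive definite, and $x\cdot\nabla\psi>0$ in $\bar\Omega\setminus\{0\}$.
\end{enumerate}
\end{theorem}

Secondly, the periods of the fluid particles in a steady flow can be prescribed at will.

\begin{theorem}\label{thm_period}
Let $\Omega$ be symmetric and let $b\in C^\infty([0,|\Omega|])$ be positive. Then there is a smooth steady Euler flow in $\Omega$ with a single stagnation point, in which the streamline enclosing area $a$ is traversed in time $b(a)$, for every $a\in(0,|\Omega|]$. In particular, $\Omega$ carries a smooth isochronal steady flow, and $\mathcal D_{\rm vol}(\Omega)$ contains a nonconstant closed geodesic of the $L^2$ metric.
\end{theorem}

\begin{remark}
The domain may be very elongated, and $\psi_0$ need not be symmetric or close to a steady state. We impose no sign or monotonicity condition on $f$, so Arnold's stability criteria play no role.
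\end{remark}

\begin{remark}
The minimum of $\psi_0$ has to be assumed nondegenerate. If $\Omega$ is a disc and $\psi_0$ equals $x^2+y^4$ plus a constant near its minimum, then its radial rearrangement is a constant plus a multiple of $(x^2+y^2)^{4/3}$ near the centre. This is the example given in \cite{Wu} for the vorticity problem.
\end{remark}

\begin{remark}
We do not settle the problem in convex domains with fewer than two axes of symmetry. We also do not prove that the minimizer is unique, or that every minimizer is smooth.
\end{remark}

Much more is known about Kelvin's problem. Burton \cite{Bur} and Burton and McLeod \cite{BM} constructed extremizers among the rearrangements of a vorticity. Nadirashvili \cite{Nad} studied their smoothness away from the stagnation point, and Choffrut and \v Sver\'ak \cite{CS} obtained a local correspondence between smooth steady states and orbits in an annulus. Our starting point was the work of Wu \cite{Wu} on the H\"older regularity and the elliptic stagnation points of the minimizer in convex domains. In that problem $f$ is bounded and monotone from the outset. In the Dirichlet problem $f$ is a Lagrange multiplier, and a priori it need not even be a function. We make no use of convexity of the streamlines, which Zhang \cite{Zha} recently showed can fail even for stable solutions in convex domains.

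For the Dirichlet problem, the closest earlier result is due to Constantin, Drivas and Ginsberg \cite{CDG}. Under nondegeneracy hypotheses, they deform a given steady flow to a nearby domain by composing its stream function with a diffeomorphism. To our knowledge, \Cref{thm_main} is the first existence theorem for smooth minimizers beyond \Cref{thm_disc} that is not perturbative. For isochronal flows, whose basic examples have constant vorticity in an ellipse, we refer to \cite{DE}.

In plasma physics, prescribing the area inside each flux curve leads to the generalized differential equations of Grad, Hu and Stevens \cite{GHS}. Laurence and Stredulinsky \cite{LS} studied their weak solutions variationally. Moffatt \cite{Mof} proposed magnetic relaxation as a way of producing Euler flows of prescribed topology, and Parker \cite{Par} argued that such equilibria typically contain current sheets. \Cref{thm_main} says that, with a single magnetic axis in a symmetric domain, the least energy is reached without any current sheet.

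The key tool is an identity for solutions of \eqref{semilinear}. Take $k=2$, with Cartesian coordinates $(x,y)$ and polar angle $\alpha$. If $\psi_x/x$ and $\psi_y/y$ are positive, then
\begin{equation}\label{key}
 f'(\psi)-\cos^2\alpha\,\Big|\nabla\log\frac{\psi_x}x\Big|^2-\sin^2\alpha\,\Big|\nabla\log\frac{\psi_y}y\Big|^2
\end{equation}
is a divergence. This combines the classical ground state substitution with the localization formula for Schr\"odinger operators \cite[Chapter 3]{CFKS}. Although nothing is known about $f'$, the integral of $f'(\psi)$ involves only the distribution function of $\psi$, which is smooth and prescribed. So we may integrate by parts in the level variable, and we obtain a bound for the logarithm of the velocity in a weighted $H^1$ space. This bound is scale invariant. It excludes vortex sheets and additional stagnation points, and it controls the eccentricity of the streamlines near the origin.

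The paper is arranged as follows. \Cref{sec_prelim} contains preliminaries. In \Cref{sec_pen} we introduce a penalized problem, and in \Cref{sec_log} we prove the logarithmic estimate for its minimizers. In \Cref{sec_away} we show that their limit is smooth away from the origin. In \Cref{sec_quad} we show that it is asymptotically quadratic at the origin. In \Cref{sec_centre} we prove smoothness there, using Newton's theorem on elliptic shells, and we deduce \Cref{thm_main,thm_period}.

\vspace{3mm}
\noindent\textbf{Notation.} We write $x_j=x\cdot e_j$, $\partial_j=e_j\cdot\nabla$ and $\Omega_j=\Omega\cap\{x_j>0\}$. Polar coordinates are $(r,\alpha)$, arclength is $\ell$, and $\nu$ is the outer unit normal. The disc of radius $r$ about the origin is $B_r$, unless another centre is named. The distribution function of $\psi$ is $\psi^*(t)=|\{\psi<t\}|$, and $q=|\nabla\psi|$. We set $A=|\Omega|$ and $m=\min\psi_0$, and $h:[0,A]\to[m,0]$ is the inverse of $\psi_0^*$. A function is \emph{symmetric} if, on every line parallel to some $e_j$, it is an even function of $x_j$ that is nondecreasing in $|x_j|$. Positive constants $c,C$ do not depend on the penalization parameter $\epsilon$ unless we say so. We write $X\asymp Y$ for $cY\le X\le CY$.

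\section{Preliminaries on orbits and streamlines}\label{sec_prelim}

In this section we recall the classification of admissible orbits and record some facts about symmetric functions.

\begin{lemma}\label{lem_normal}
If $\psi_0$ is admissible, then $h\in C^\infty([0,A])$ and $h'>0$. Two admissible functions with the same distribution function lie on the same orbit.
\end{lemma}

\begin{proof}
By the isochore Morse lemma \cite{CV}, there is an area-preserving chart $\eta$ around the minimum in which $\psi_0$ is a smooth function of $|z|^2$ with positive derivative. Comparing areas gives $\psi_0(\eta(z))=h(\pi|z|^2)$. This proves the claims about $h$ near $0$, and elsewhere they follow from the implicit function theorem.

Continue the image of the positive real axis to a smooth curve that reaches $\partial\Omega$ and is transversal to the level curves. Define $\eta(\sqrt{a/\pi}\,e^{i\alpha})$ by starting at the point of this curve on the level $h(a)$ and following $\nabla^\perp\psi_0$ for the fraction $\alpha/2\pi$ of a period. These action-angle variables extend $\eta$ to an area-preserving diffeomorphism from the closed disc of area $A$ onto $\bar\Omega$. The normal form $h(\pi|z|^2)$ depends only on $\psi_0^*$.
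\end{proof}

From now on $\Omega$ is symmetric. We often use
\begin{equation}\label{frame}
 \frac2k\sum_{j=1}^k(y\cdot e_j)(z\cdot e_j)=y\cdot z,\qquad y,z\in\R^2 .
\end{equation}
On $\partial\Omega$ we have $x_j\nu_j\ge0$, and $\nu_j=0$ where $x_j=0$. So \eqref{frame} gives $x\cdot\nu>0$.

\begin{lemma}\label{lem_inradius}
Let $\psi\in C(\bar\Omega)\cap C^1(\bar\Omega\setminus\{0\})$ be symmetric and vanish on $\partial\Omega$. If $t\le 0$ and $\{\psi<t\}\subset B_L$, then $\{\psi<t\}$ contains the disc about the origin of radius $c\,\psi^*(t)/L$, where $c=c(k)$.
\end{lemma}

\begin{proof}
Extend $\psi$ by zero. The axes divide the plane into $2k$ congruent closed sectors. Let $K$ be one of them. On $K$ the vector $\nabla\psi$ belongs to $K$, since $x_j\partial_j\psi\ge0$ for all $j$. As the opening of $K$ is at most $\pi/2$, the function $\psi$ is nondecreasing in $K$ along every direction belonging to $K$.

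Suppose $\psi(p)\ge t$. By reflection we may take $p\in K$, and then $\psi\ge t$ on $p+K$. The rest of $K$ lies within distance $|p|$ of $\partial K$. Hence $\psi^*(t)\le C|p|L$.
\end{proof}

Let now $\psi$ be a smooth solution of $\Delta\psi=f(\psi)$ in a ring filled by closed streamlines around the origin, with $\partial_r\psi>0$. The streamlines are polar graphs. Their period and circulation are
\begin{equation}\label{TG}
 T(t)=\oint_{\psi=t}\frac{d\ell}q=\int_0^{2\pi}\frac{r\,d\alpha}{\partial_r\psi}=(\psi^*)'(t),\qquad \Gamma(t)=\oint_{\psi=t}q\,d\ell ,
\end{equation}
and $\Gamma'=fT$. Let $\theta$ be the locally defined argument of $\nabla\psi$. Any two directional derivatives $g,\tilde g$ of $\psi$ solve the linear equation $\Delta g=f'(\psi)g$, so $g\nabla\tilde g-\tilde g\nabla g$ is divergence free. In particular,
\begin{equation}\label{theta}
 \dv(q^2\nabla\theta)=0 .
\end{equation}
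The curvature of a streamline is $\partial_\ell\theta$, and $\dv(q^{-2}\nabla\psi)=(2q\,\partial_\ell\theta-f(\psi))q^{-2}$. Since $T$ is the flux of $q^{-2}\nabla\psi$, we obtain
\begin{equation}\label{period}
 T'(t)=2\oint_{\psi=t}\frac{\partial_\ell\theta}{q^2}\,d\ell-f(t)\oint_{\psi=t}\frac{d\ell}{q^3}.
\end{equation}

\section{A penalized problem}\label{sec_pen}

In this section we approximate the minimization problem by problems whose nonlinearity is Lipschitz. Let $\mathcal R\subset L^2(\Omega)$ be the closed set of functions equimeasurable with $\psi_0$. For $\epsilon>0$ and $\psi\in H_0^1(\Omega)$, define
\[
 J_\epsilon(\psi):=E(\psi)+\frac1{2\epsilon}\dist_{L^2}(\psi,\mathcal R)^2 .
\]

\begin{proposition}\label{prop_pen}
$J_\epsilon$ has a symmetric minimizer $\psi=\psi_\epsilon$ with the following properties.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item $m\le\psi\le0$, and $\psi$ solves \eqref{semilinear} with the Lipschitz function
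\begin{equation}\label{feps}
 f(t)=f_\epsilon(t)=\epsilon^{-1}\big(t-h(\psi^*(t))\big),\qquad \psi(0)\le t\le0 .
\end{equation}
In particular $f(0)=0$.
\item $\psi\in C^{2,1/2}(\bar\Omega)\cap C^\infty(\bar\Omega\setminus\{0\})$ and $\partial_r\psi>0$ in $\bar\Omega\setminus\{0\}$. Each quotient $w_j:=\partial_j\psi/x_j$ extends to a positive continuous function on $\Omega$.
\item Along a sequence $\epsilon\to0$, the functions $\psi_\epsilon$ converge strongly in $H^1_0(\Omega)$ to a minimizer $\bar\psi$ of $E$ on $\mathcal R\cap H_0^1(\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The penalty is continuous on $L^2$, so the minimizers form a nonempty compact subset of $L^2$. Let $\psi$ be one of them, and let $\psi_\#$ be its increasing rearrangement on $(0,A)$. By \cite{Ryff}, $\psi=\psi_\#\circ\mu$ for a measure-preserving map $\mu:\Omega\to(0,A)$. Rearrangement is a contraction in $L^2$, so $\tilde\psi=h\circ\mu$ is a nearest point of $\mathcal R$ to $\psi$, and the distance is $\|\psi_\#-h\|_{L^2}$. Thus $\psi$ also minimizes $E+\frac1{2\epsilon}\|\cdot-\tilde\psi\|_{L^2}^2$, and
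\begin{equation}\label{EL}
 -\epsilon\Delta\psi+\psi=\tilde\psi .
\end{equation}
It follows that $\psi\in W^{2,p}(\Omega)$ for all $p<\infty$, that $m\le\psi<0$ in $\Omega$, and that $\partial_\nu\psi>0$ on $\partial\Omega$.

On a level set $\{\psi=t\}$ we have $\Delta\psi=0$, and hence $\tilde\psi=t$, almost everywhere. The level sets of $\tilde\psi$ are null, so those of $\psi$ are null too. Therefore $\mu=\psi^*(\psi)$, and \eqref{EL} is \eqref{semilinear} with \eqref{feps}.

Choose a minimizer for which $\int|x|^2|\psi|$ is least. Steiner symmetrization of $|\psi|$ in the direction $e_j$ preserves $H^1_0(\Omega)$ and the penalty, and it does not increase $E$ \cite{Kaw}. It strictly decreases $\int|x|^2|\psi|$ unless it leaves $|\psi|$ unchanged. Hence $\psi$ is symmetric, and so is $\tilde\psi=h(\psi^*(\psi))$.

By \eqref{EL}, the nonnegative function $\partial_j\psi$ is a weak supersolution of $-\epsilon\Delta+1$ in $\Omega_j$. It is not identically zero, so it is positive. Near an interior point of the axis, compare it in a half disc with the solution of the homogeneous equation having the same boundary values. Hopf's lemma gives $\partial_j\psi\ge c_\epsilon x_j$ near that point. With \eqref{frame} and $x\cdot\nu>0$, this yields $x\cdot\nabla\psi\ge c_\epsilon|x|^2$ in $\bar\Omega$.

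By \eqref{TG}, $T$ is bounded. So $f$ is Lipschitz and $\psi\in C^{2,1/2}(\bar\Omega)$. If $\psi\in C^{n,1/2}$ away from the origin, then the polar graphs, and hence $\psi^*$ and $f$, are $C^{n,1/2}$ on $(\psi(0),0]$. Schauder theory then gives $\psi\in C^{n+2,1/2}$ away from the origin. This proves (1) and (2).

Finally, $J_\epsilon(\psi_\epsilon)\le\inf_{\mathcal R\cap H_0^1}E$. So any weak limit lies in $\mathcal R$ and is a minimizer, and the norms converge. This gives (3).
\end{proof}

The next lemma is where the smoothness of the prescribed distribution enters.

\begin{lemma}\label{lem_fprime}
The functions $\psi=\psi_\epsilon$ and $f=f_\epsilon$ satisfy
\[
 -\int_\Omega f'(\psi)\,dx\ge\frac{\Delta\psi(0)}{h'(0)}-C .
\]
\end{lemma}

\begin{proof}
In this proof we regard $\Gamma$ as a function of the enclosed area $a=\psi^*(t)$. Then $\Gamma\ge0$, $\Gamma(0)=0$ and $\Gamma'(a)=f(t)$. By \eqref{feps},
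\begin{equation}\label{Teps}
 1=h'(a)T(t)+\epsilon f'(t).
\end{equation}
The coarea formula and $\tilde\psi=\psi-\epsilon f(\psi)$ give
\[
 \int_0^A\Gamma h'\,da=\int_\Omega\nabla\psi\cdot\nabla\tilde\psi=\int_\Omega|\nabla\psi|^2+\epsilon\int_\Omega f(\psi)^2=2J_\epsilon(\psi).
\]
Hence $\int_0^A\Gamma\,da\le C$.

Next we bound $\Gamma(A)$. By Pohozaev's identity and \eqref{Teps},
\[
 \frac14\oint_{\partial\Omega}q^2\,x\cdot\nu\,d\ell=\int_{\psi(0)}^0\psi^*f\,dt=\int_0^Aa\,h'\,\Gamma'\,da+\epsilon\int_{\psi(0)}^0\psi^*ff'\,dt .
\]
As $f(0)=0$, the last term equals $-\frac\epsilon2\int f^2T\,dt\le0$. After an integration by parts, the preceding term is at most $C\Gamma(A)+C$. The left side is at least $c\,\Gamma(A)^2$. Thus $\Gamma(A)\le C$.

Put $b=1/h'$. By \eqref{Teps}, $-f'T=-bf'+\epsilon b(f')^2\ge-bf'$. Therefore
\[
 -\int_\Omega f'(\psi)\,dx\ge-\int_{\psi(0)}^0b(\psi^*(t))f'(t)\,dt=b(0)f(\psi(0))+\int_0^Ab'\,\Gamma'\,da .
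\]
The last integral equals $b'(A)\Gamma(A)-\int_0^Ab''\Gamma\,da$, which is bounded.
\end{proof}

\section{A logarithmic estimate for the velocity}\label{sec_log}

In this section we prove the main a priori estimate. Fix $\rho>0$ with $\bar B_{2\rho}\subset\Omega$, and a radial cutoff $0\le\chi\le1$ supported in $B_{2\rho}$ with $\chi=1$ on $B_\rho$. Let $\Delta\phi=1$ in $\Omega$ with $\phi=0$ on $\partial\Omega$. The harmonic function $\partial_j\phi$ is positive in $\Omega_j$. So the vector field $\chi x+(1-\chi)\nabla\phi$ does not vanish in $\bar\Omega\setminus\{0\}$. Let $N$ be its direction and put $N_j=N\cdot e_j$. Then $N$ commutes with the $k$ reflections, and
\[
 N=x/r\ \text{ in }B_\rho,\qquad N=\nu\ \text{ on }\partial\Omega,\qquad N_j>0\ \text{ in }\Omega_j .
\]
Outside $B_\rho$, the field $N$ is smooth and $|N_j|\le C|x_j|$.

\begin{proposition}\label{prop_log}
Let $\psi=\psi_\epsilon$, where $\epsilon$ is small and belongs to the sequence in \Cref{prop_pen}(3). Let $\lambda_j=\log w_j$. Then
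\begin{equation}\label{main_est}
 \mathcal D:=\sum_{j=1}^k\int_\Omega N_j^2|\nabla\lambda_j|^2dx\le C .
\end{equation}
Moreover, $\|\log\partial_j\psi\|_{H^1(U)}\le C(U)$ for every Lipschitz domain $U\subset\Omega_j$ with $N_j>0$ on $\bar U$.
\end{proposition}

\begin{proof}
\emph{Step 1: the identity.} Let $g=\partial_j\psi$, $\delta>0$, $0<r_0<\rho$, and $V=\Omega_j\setminus\bar B_{r_0}$. Multiplying $\Delta g=f'(\psi)g$ by $N_j^2/(g+\delta)$ gives
\[
 \int_V\big|\nabla N_j-N_j\nabla\log(g+\delta)\big|^2-\int_V\frac{g\,f'(\psi)}{g+\delta}N_j^2=\int_V|\nabla N_j|^2-\int_{\partial V}\frac{N_j^2\,\partial_\nu g}{g+\delta}\,d\ell .
\]
We let $\delta\to0$, using Fatou's lemma for the first term, and examine the three parts of $\partial V$.

On the axis, $N_j=0$. On $\partial\Omega$ we have $N_j=\nu_j$ and $g=q\nu_j$, so the integrand converges boundedly to $\nu_j\partial_\nu\partial_j\psi/q$. By \eqref{frame} and $f(0)=0$,
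\[
 \frac2k\sum_j\frac{\nu_j\,\partial_\nu\partial_j\psi}q=\frac{\partial_\nu^2\psi}q=-\kappa ,
\]
where $\kappa$ is the curvature of $\partial\Omega$. On $\partial B_{r_0}$ we have $\partial_r\log g=1/r+\partial_r\lambda_j$. Since $\psi\in C^{2,1/2}$ and $\nabla g(0)=w_j(0)e_j$,
\[
 x_j\nabla\lambda_j=\nabla g/w_j-e_j=O_\epsilon(r^{1/2}).
\]
Thus $\partial_r\lambda_j$ contributes nothing on $\partial B_{r_0}$ as $r_0\to0$.

Add the reflected inequality on the other side of the axis, sum over $j$, and multiply by $2/k$. Each of the two boundary curves contributes $2\pi$, and we get
\begin{equation}\label{summed}
 \frac2k\sum_j\int_{\Omega\setminus B_{r_0}}\big|\nabla N_j-N_j\nabla\log|\partial_j\psi|\big|^2-\int_{\Omega\setminus B_{r_0}}f'(\psi)\le\int_{\Omega\setminus B_{r_0}}|\nabla N|^2+4\pi+o(1).
\end{equation}
Outside $B_\rho$ the $j$th integrand on the left is at least $\frac12N_j^2|\nabla\lambda_j|^2-C$. Inside $B_\rho$ it equals
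\[
 N_j^2|\nabla(\lambda_j+\log r)|^2=N_j^2\Big(|\nabla\lambda_j|^2+\frac2r\,\partial_r\lambda_j+\frac1{r^2}\Big).
\]
There $|\nabla N|^2=r^{-2}$, so the divergent terms on the two sides of \eqref{summed} cancel. Also $N_j$ depends only on $\alpha$ in $B_\rho$, with $\int_0^{2\pi}N_j^2\,d\alpha=\pi$. Integrating $\partial_r\lambda_j$ along rays and letting $r_0\to0$, we find
\[
 \frac{\mathcal D}k-\int_\Omega f'(\psi)\le C+\frac{4\pi}k\sum_j\lambda_j(0)-\frac4k\sum_j\int_0^{2\pi}N_j^2\,\lambda_j(\rho,\alpha)\,d\alpha .
\]
By \eqref{frame}, the mean of the numbers $w_j(0)=\partial_j^2\psi(0)$ is $\Delta\psi(0)/2$. Hence the term with $\lambda_j(0)$ is at most $4\pi\log(\Delta\psi(0)/2)$. \Cref{lem_fprime} puts a positive multiple of $\Delta\psi(0)$ on the left, which absorbs this logarithm. Therefore
\begin{equation}\label{almost}
 \mathcal D\le C+4\sum_j\Big|\int_0^{2\pi}N_j^2\,\lambda_j(\rho,\alpha)\,d\alpha\Big| .
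\end{equation}

\emph{Step 2: absorption.} The limit $\bar\psi$ is nonzero and lies in $H_0^1$, so $\partial_j\bar\psi\not\equiv0$ in $\Omega_j$. By strong convergence there is a fixed disc, compactly contained in $\Omega_j$, in which $|\lambda_j|\le C$ on a set of measure at least $c$. Any $U$ as in the statement can be joined to this disc inside $\Omega_j$. Poincar\'e's inequality then gives
\begin{equation}\label{poinc}
 \|\lambda_j\|_{H^1(U)}\le C(U)(1+\sqrt{\mathcal D}).
\end{equation}

Regard the restriction of $\lambda_j$ to $B_\rho$ as a function on the ball of radius $\rho$ in $\R^3\times\R$, with $|x_j|$ as the radial variable in $\R^3$. Lebesgue measure becomes a multiple of $x_j^2\,dx$, and $\int_{B_\rho}x_j^2|\nabla\lambda_j|^2\le\rho^2\mathcal D$. Use the Poincar\'e and trace inequalities in this ball, together with \eqref{poinc} for one disc $U\subset B_\rho$. They bound the last term in \eqref{almost} by $C(1+\sqrt{\mathcal D})$. As $\mathcal D$ is finite by \eqref{almost}, this proves \eqref{main_est}. The second assertion follows from \eqref{poinc}.
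\end{proof}

\section{Smoothness away from the stagnation point}\label{sec_away}

In this section we pass to the limit $\epsilon\to0$.

\begin{theorem}\label{thm_away}
The minimizer $\bar\psi$ is symmetric and belongs to $C(\bar\Omega)\cap C^\infty(\bar\Omega\setminus\{0\})$, with $\bar\psi(0)=m$. In $\bar\Omega\setminus\{0\}$ it satisfies $\partial_r\bar\psi>0$ and solves \eqref{semilinear} for some $f\in C^\infty((m,0])$. The functions $w_j=\partial_j\bar\psi/x_j$ are smooth and positive in $\Omega\setminus\{0\}$, and \eqref{main_est} holds for them.
\end{theorem}

A bound for $\log\partial_j\psi$ in $H^1$ just fails to give a pointwise bound. The three lemmas below close this gap, and they will be used again for rescaled solutions. We recall that, by Trudinger's inequality, a bound for $\log g$ in $H^1(U)$ gives bounds for $g$ and $1/g$ in every $L^p(U)$ with $p<\infty$.

\begin{lemma}\label{lem_vort}
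Let $\psi$ be a smooth solution of $\Delta\psi=f(\psi)$ in a bounded Lipschitz domain $S$. Suppose that $\log|\partial_1\psi|$ and $\log|\partial_2\psi|$ have $H^1(S)$ norm at most $K$. Then
\[
 \int_\R|f(t)|^{3/2}\,\mathcal H^1(S\cap\{\psi=t\})\,dt\le C(K,S).
\]
\end{lemma}

\begin{proof}
Since $e_1$ and $e_2$ are independent, $q$ is bounded in every $L^p(S)$ with $p<\infty$, and $D^2\psi$ is bounded in $L^p(S)$ for $p<2$. By the coarea formula, the integral equals $\int_S|\Delta\psi|^{3/2}q\,dx$.
\end{proof}

\begin{lemma}\label{lem_local}
Let $e$ be a unit vector. Let $U$ be either a disc, or the intersection of $\Omega$ with a sufficiently small disc centred at a point of $\partial\Omega$ where $\nu\cdot e\ne0$. Let $U'$ be obtained from $U$ by halving the radius. Suppose that $\psi\in C^\infty(\bar U)$ solves $\Delta\psi=f(\psi)$, and that it vanishes on $\partial\Omega\cap\bar U$ in the second case. If $g=e\cdot\nabla\psi>0$ and
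\[
 \|\psi\|_{L^\infty(U)}+\|\log g\|_{H^1(U)}+\|f\|_{L^{3/2}(\psi(U))}\le K ,
\]
then $g\ge c$ in $U'$ and $\|\psi\|_{C^{1,\beta}(U')}\le C$. Here $c,C,\beta>0$ depend only on $K$, $U$ and $e$.
\end{lemma}

\begin{proof}
We shrink the radius finitely many times without changing the notation. In this proof discs have arbitrary centres.

\emph{Step 1: the slope is bounded.} Changing variables along lines parallel to $e$ gives $\int_U|f(\psi)|^{3/2}g\le C$. By H\"older's inequality, $\Delta\psi$ is bounded in $L^{4/3}$. So $\psi$ is bounded in $W^{2,4/3}$, hence in $W^{1,4}$ and in $C^{1/2}$.

The slope $\zeta=(e^\perp\cdot\nabla\psi)/g$ satisfies
\[
 \dv(g^2\nabla\zeta)=0,\qquad |\nabla\zeta|\le\frac{|D^2\psi|+q|\nabla\log g|}g .
\]
Thus $\zeta$ is bounded in $W^{1,1}$, and so it is bounded on a suitable concentric circle. On $\partial\Omega$ it equals the fixed smooth function $(\nu\cdot e^\perp)/(\nu\cdot e)$. The maximum principle gives $|\zeta|\le C$.

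\emph{Step 2: the slope is H\"older continuous.} This is a planar case of the weighted theory in \cite{FKS}, and we include the short classical argument. Extend $\log g$ to $H^1(\R^2)$. By the scale invariant form of Trudinger's inequality,
\begin{equation}\label{A2}
 \int_{B_{4r}}g^2\int_{B_{4r}}g^{-2}\le Cr^4
\end{equation}
for every disc.

Let $B_{4r}\subset U$, and let $W>0$ solve $\dv(g^2\nabla W)=0$ there. Test with $\chi^2/W$, where $\chi$ is a cutoff for $B_{2r}$ in $B_{4r}$. This gives
\[
 \int_{B_{2r}}g^2|\nabla\log W|^2\le Cr^{-2}\int_{B_{4r}}g^2 .
\]
By \eqref{A2}, $\int_{B_{2r}}|\nabla\log W|\le Cr$. So $\log W$ has bounded oscillation on some concentric circle of radius between $r$ and $2r$. The maximum principle yields $\sup_{B_r}W\le C\inf_{B_r}W$.

If the disc is centred on $\partial\Omega$, let $W_0$ be the infimum of $W$ on $B_{4r}\cap\partial\Omega$, and test with $\chi^2(1/W-1/W_0)_+$. The same argument bounds the oscillation of $\log\min(W,W_0)$ on an arc ending on $\partial\Omega$. Hence $W\ge cW_0$ in $B_r\cap\Omega$.

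Apply these two facts to $\sup\zeta-\zeta$ and $\zeta-\inf\zeta$. In both cases we get
\[
 \osc_{B_r\cap U}\zeta\le(1-c)\osc_{B_{4r}\cap U}\zeta+Cr .
\]
So $\zeta$ is bounded in $C^\gamma$ for some $\gamma\in(0,1)$.

\emph{Step 3: the speed.} Let $F'=f$, and let $p=F(\psi)-q^2/2$ be the pressure. A direct computation gives $|\nabla p|=g^2|\nabla\zeta|$. Apply Caccioppoli's inequality to $\zeta$, subtracting a smooth extension of its boundary values near $\partial\Omega$. We get $\int_{B_r\cap U}g^2|\nabla\zeta|^2\le Cr^{2\gamma-2}\int_{B_{2r}}g^2$. Hence
\[
 \int_{B_r\cap U}|\nabla p|\le Cr^{\gamma-1}\int_{B_{2r}}g^2\le Cr^{1+\gamma/2}.
\]
By Morrey's lemma, $p$ has a bounded H\"older seminorm. So does $F(\psi)$, since $|F(t)-F(t')|\le K|t-t'|^{1/3}$.

It follows that $q^2$ and $g^2=q^2/(1+\zeta^2)$ are bounded in some $C^\beta$. If $g^2=\delta$ at a point and $\delta$ is small, then $g^2\le2\delta$ within distance $c\delta^{1/\beta}$ of that point. So $\int g^{-2n}\ge c\,\delta^{2/\beta-n}$. Taking $n>2/\beta$ shows that $\delta\ge c$. The H\"older bounds for $g^2$ and $\zeta$ now give that for $\nabla\psi$.
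\end{proof}

\begin{lemma}\label{lem_boot}
Let $\psi\in C^{1,\beta}$, with $0<\beta<1$, in a ring $\{t_1<\psi<t_2\}$ around the origin on which $\partial_r\psi\ge c$ and $r\asymp1$. Suppose that $\Delta\psi=f(\psi)$ and \eqref{theta} hold weakly, that \eqref{period} holds for almost every $t$, and that $T$ is smooth. Then $\psi$ and $f$ are smooth. On smaller rings their $C^n$ norms are bounded in terms of these data and finitely many derivatives of $T$. If the outer streamline is $\partial\Omega$, the same holds up to $\partial\Omega$.
\end{lemma}

\begin{proof}
Suppose $\psi\in C^{n+1,\beta}$ with $n\ge0$. The coefficient in \eqref{theta} is positive and $C^{n,\beta}$, and on $\partial\Omega$ the function $\theta$ is the smooth normal angle. By the Schauder estimates for equations in divergence form \cite{GT}, $\theta\in C^{n+1,\beta}$. Writing the streamlines as polar graphs, we see that both integrals in \eqref{period} are $C^{n,\beta}$ functions of $t$. The second one is bounded below. Thus $f\in C^{n,\beta}$, and $\psi\in C^{n+2,\beta}$.
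\end{proof}

\begin{proof}[Proof of \Cref{thm_away}]
Fix $t_1\in(m,0)$. For small $\epsilon$ we have $\psi_\epsilon^*(t_1)\ge c$. By \Cref{lem_inradius}, the streamlines of level at least $t_1$ stay outside a fixed disc $B_{r_1}$.

Choose a point of $\partial\Omega$ at which no $\nu_j$ vanishes. Let $S$ be the part of $\Omega\setminus\bar B_{r_1}$ lying in a thin sector around the ray through this point. No $N_j$ vanishes on $\bar S$, and each of these streamlines crosses $S$ with length at least $c$. By \Cref{prop_log}, reflection symmetry and \Cref{lem_vort},
\begin{equation}\label{fbound}
 \|f_\epsilon\|_{L^{3/2}(t_1,0)}\le C(t_1).
\end{equation}

Let $x^0\in\bar\Omega\setminus\{0\}$. After a reflection, $N_j(x^0)>0$ for some $j$, and $\log\partial_j\psi_\epsilon$ is bounded in $H^1$ near $x^0$. From any point $x$ close to $x^0$, follow a short segment of fixed length in the direction $-e_j$. By the trace inequality and Jensen's inequality, $\psi_\epsilon$ decreases by at least $c$ along this segment. Hence $\psi_\epsilon\ge m+c$ near $x^0$.

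So \eqref{fbound} allows us to apply \Cref{lem_local} near $x^0$. On each compact subset of $\bar\Omega\setminus\{0\}$, the functions $\psi_\epsilon$ are therefore bounded in some $C^{1,\beta}$, and they satisfy $\partial_r\psi_\epsilon\ge c$ by \eqref{frame}. By \eqref{theta}, their angles $\theta_\epsilon$ are locally bounded in $C^{1,\beta}$ too.

It follows that $\psi_\epsilon$ and $\theta_\epsilon$ converge locally in $C^1$. The periods $T_\epsilon$ and the two integrals in \eqref{period} converge locally uniformly on $(m,0]$. Along a subsequence, $f_\epsilon$ converges weakly in $L^{3/2}_{\rm loc}((m,0])$ to some $f$. So \eqref{theta} and the integrated form of \eqref{period} pass to the limit. So does the equation $\Delta\psi_\epsilon=f_\epsilon(\psi_\epsilon)$, as one sees by writing $\int f_\epsilon(\psi_\epsilon)\varphi\,dx$ with the coarea formula.

Since $\bar\psi\in\mathcal R$, its period function is $T=(\psi_0^*)'$, which is smooth. \Cref{lem_boot} shows that $\bar\psi$ and $f$ are smooth. The discs $B_{r_1}$ found above show that $\bar\psi(x)\to m$ as $x\to0$. We have $\partial_j\bar\psi>0$ in $\Omega_j$ by \Cref{lem_local}, and $w_j>0$ on the axis by Hopf's lemma. Finally, \eqref{main_est} passes to the limit by lower semicontinuity.
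\end{proof}

\section{The structure of the stagnation point}\label{sec_quad}

In this section we show that the minimizer is asymptotically quadratic at the origin. Put $v=\bar\psi-m$ and $\omega(s)=f(m+s)$, so that $\Delta v=\omega(v)$ away from the origin. We now regard $T$ and $\Gamma$ as functions of the level $s$ of $v$. By \Cref{lem_normal}, $T$ is smooth and positive up to $s=0$. Let $D_s=\{v<s\}$ and $v_R(x)=R^{-2}v(Rx)$.

\begin{proposition}\label{prop_quad}
Near the origin, $v\asymp|x|^2$ and $x\cdot\nabla v\asymp|x|^2$. Moreover,
\[
 |D^iv|\le C_i|x|^{2-i},\qquad |\omega^{(i)}(s)|\le C_is^{-i}\qquad\text{for all }i\ge0 .
\]
Every sequence $R\to0$ has a subsequence along which $v_R$ converges locally uniformly to a positive definite quadratic form.
\end{proposition}

The estimate \eqref{main_est} alone would allow the streamlines to become slowly more eccentric as they shrink. To exclude this, we use \eqref{key} a second time.

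\begin{lemma}\label{lem_energy}
$\mathcal E(s):=\int_{D_s}|\nabla v|^2dx\le Cs^2$.
\end{lemma}

\begin{proof}
Fix $s_0$ with $\bar D_{s_0}\subset B_\rho$, and let $0<s<s_0$. In $B_\rho\setminus\{0\}$, where $N_j=x_j/r$, define
\[
 Y=\frac2k\sum_jN_j^2\Big(\nabla\lambda_j+2\lambda_j\frac x{r^2}\Big),\qquad \Lambda=\sum_j|N_j||\nabla\lambda_j| .
\]
By \Cref{thm_away}, $\Lambda\in L^2(B_\rho)$. We have $\dv(x_j^2\nabla w_j)=\omega'(v)x_j^2w_j$ and $\dv(N_j^2x/r^2)=0$. Hence
\[
 \dv Y=\omega'(v)-\frac2k\sum_jN_j^2|\nabla\lambda_j|^2\le\omega'(v).
\]
Integrate over $D_{s_0}\setminus D_s$ and use $\omega T=\Gamma'$. This gives
\[
 \omega(s)T(s)\le\oint_{\partial D_s}Y\cdot\nu\,d\ell+C-\int_s^{s_0}\Gamma'\,(\log T)'\,ds' .
\]
Since $\int_0^{s_0}\Gamma=\mathcal E(s_0)<\infty$, an integration by parts bounds the last term by $C+C\Gamma(s)$.

We now estimate the flux of $Y$. By \eqref{frame} and the concavity of the logarithm, $\frac2k\sum_jN_j^2\lambda_j\le\log(\partial_rv/r)$. So
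\[
 \oint_{\partial D_s}Y\cdot\nu\,d\ell\le\oint_{\partial D_s}\Lambda\,d\ell+2\int_0^{2\pi}\log\frac{r\,\partial_rv}{r^2}\,d\alpha ,
\]
where the last integral is taken along $\partial D_s$. On this curve $\int r\,\partial_rv\,d\alpha\le\Gamma(s)$. Its length is at most $\sqrt{T\Gamma}$ and $|D_s|\ge cs$, so \Cref{lem_inradius} gives $r\ge cs/\sqrt{\Gamma(s)}$ on it. By Jensen's inequality, the last term is at most $8\pi\log(C\Gamma(s)/s)$. Therefore
\[
 \omega_+(s)T(s)\le C\Big(1+\Gamma(s)+\Big(\frac{\Gamma(s)}s\Big)^{1/4}+\oint_{\partial D_s}\Lambda\,d\ell\Big).
\]
Integrating in $s$ and applying H\"older's inequality, we obtain
\begin{equation}\label{omegaplus}
 \int_{D_s}\omega_+(v)\,dx\le C\Big(s+\mathcal E+\mathcal E^{1/4}s^{1/2}+\int_{D_s}\Lambda|\nabla v|\Big)\le C\big(s+\sqrt{\mathcal E(s)}\big).
\end{equation}

A point has zero capacity. So there are cutoffs $0\le\chi_n\le1$, vanishing near the origin, with $\chi_n\to1$ in $H^1$. Test $\Delta v=\omega(v)$ with $(s-v)_+\chi_n$ and let $n\to\infty$. This gives $\mathcal E(s)\le s\int_{D_s}\omega_+(v)$. With \eqref{omegaplus} we get $\mathcal E\le Cs(s+\sqrt{\mathcal E})$, and the lemma follows.
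\end{proof}

\begin{proof}[Proof of \Cref{prop_quad}]
By \Cref{lem_energy}, there is a level between $s$ and $2s$ with $\Gamma\le Cs$. The corresponding streamline has length at most $C\sqrt s$, so $D_s\subset B_{C\sqrt s}$. \Cref{lem_inradius} then gives $B_{c\sqrt s}\subset D_s$. Thus $v\asymp|x|^2$, and $\nabla v_R$ is bounded in $L^2_{\rm loc}(\R^2)$.

By the scale invariance of \eqref{main_est}, $\nabla\log\partial_jv_R$ is bounded in $L^2$ on compact subsets of $\{x_j>0\}$. For a small fixed $\delta$, consider the rectangle $\{\delta<x_j<1,\ |x\cdot e_j^\perp|<\delta\}$. The integral of $\partial_jv_R$ over it is at least $2\delta(c-C\delta^2)>0$. Together with the $L^2$ bound, this shows that $\partial_jv_R\asymp1$ on a subset of measure at least $c$. So $\log\partial_jv_R$ is bounded in $H^1_{\rm loc}(\{x_j>0\})$.

The function $v_R$ has nonlinearity $\omega(R^2s)$ and period $T(R^2s)$. \Cref{lem_vort}, applied in a sector that avoids the axes, bounds this nonlinearity in $L^{3/2}_{\rm loc}(0,\infty)$. \Cref{lem_local,lem_boot} now give $\partial_rv_R\ge c$ and bounds for all derivatives of $v_R$ and of its nonlinearity, on compact subsets of $\R^2\setminus\{0\}$ and $(0,\infty)$ respectively. These are the stated estimates.

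Let $P$ be a limit of $v_R$. The integral in \eqref{main_est} over $B_R$ tends to zero with $R$, so each $\partial_jP/x_j$ is constant. Thus $\nabla P$ is linear. Since $P\asymp|x|^2$, it is a positive definite quadratic form.
\end{proof}

\section{Smoothness at the stagnation point}\label{sec_centre}

In this section we complete the proofs of the main theorems.

\begin{theorem}\label{thm_centre}
The function $v$ is smooth at the origin, $D^2v(0)$ is positive definite, and $\omega$ is smooth up to $s=0$.
\end{theorem}

Let $P$ be a positive definite quadratic form and let $\tau=|\{P<1\}|$. A linear map turns $P$ into $|z|^2$. Use $P$ and the polar angle $\xi$ of $z$ as coordinates, so that $dx=\frac\tau{2\pi}\,dP\,d\xi$. Put
\[
 \langle\varphi\rangle(s)=\frac1{2\pi}\int_0^{2\pi}\varphi(s,\xi)\,d\xi .
\]
If $\varphi$ is a polynomial, or is real analytic at the origin, then so is $\langle\varphi\rangle$ as a function of $s$.

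When we linearize at $P$, the unknown variation of the nonlinearity is a function of $P$, and the area constraint prescribes $\langle\varphi\rangle$. The next lemma shows that this linear problem has no singular solutions.

\begin{lemma}\label{lem_linear}
Let $\mu>1$ not be an integer. Let $\varphi\in H^2(\{P<s_0\})$ be smooth away from the origin, and suppose that
\[
 \Delta\varphi=\gamma(P)+\pi_1+\sigma_1,\qquad \langle\varphi\rangle=\pi_2+\sigma_2 ,
\]
where $\pi_1(x)$ and $\pi_2(s)$ are polynomials and
\[
 |D^i\sigma_1|\le K|x|^{\mu-2-i},\qquad |\sigma_2^{(i)}|\le Ks^{\mu/2-i}\qquad(i=0,1,2).
\]
Then, near the origin, $\gamma=\gamma_1+\gamma_2$ and $\varphi=\varphi_1+\varphi_2$, where $\gamma_1$ and $\varphi_1$ are smooth up to the origin and
\[
 |\gamma_2|\le CKs^{\mu/2-1},\qquad |\varphi_2|\le CK|x|^\mu .
\]
If $\pi_1=0$ and $\pi_2$ is linear, then $\|\varphi_1\|_{C^3}\le C(K+\|\varphi\|_{L^\infty}+\|\gamma(P)\|_{L^2})$ on $\{P<s_0/4\}$. The constants are uniform for $P$ in a compact set of positive definite forms.
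\end{lemma}

\begin{proof}
The measure $d\xi/2\pi$ on $\{P=s\}$ is the equilibrium measure of this ellipse. That is, its logarithmic potential is constant on $\{P\le s\}$, which is Newton's theorem on shells in the plane. By scaling, the constant is $\frac12\log s+c_0$. By the symmetry of the kernel, the double integral of $\log|x-y|$ against the measures on $\{P=s\}$ and $\{P=s'\}$ is $\frac12\log\max(s,s')+c_0$. So the Newtonian potential $G$ of $\gamma(P)\mathbf 1_{\{P<s_0\}}$ satisfies
\begin{equation}\label{newton}
 \big(s\langle G\rangle'\big)'=\frac\tau{4\pi}\,\gamma .
\end{equation}

Any function bounded by $K|x|^{\mu-2}$ is the Laplacian of a function bounded by $CK|x|^\mu$. To see this, subtract from the Newtonian kernel its Taylor polynomial of degree $\lfloor\mu\rfloor$. Let $\varphi_0$ be obtained in this way from $\sigma_1$. Interior estimates give $|D^i\varphi_0|\le CK|x|^{\mu-i}$ for $i\le2$ on $\{P<s_0/2\}$.

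Choose a polynomial $\pi_3$ with $\Delta\pi_3=\pi_1$. Then $H=\varphi-G-\varphi_0-\pi_3$ is harmonic, and \eqref{newton} gives $\gamma=\gamma_1+\gamma_2$ with
\[
 \gamma_1=\frac{4\pi}\tau\Big(s\big(\pi_2-\langle\pi_3+H\rangle\big)'\Big)',\qquad \gamma_2=\frac{4\pi}\tau\Big(s\big(\sigma_2-\langle\varphi_0\rangle\big)'\Big)' .
\]
These have the required properties. Let $\varphi_2$ solve $\Delta\varphi_2=\gamma_2(P)+\sigma_1$ with $|\varphi_2|\le CK|x|^\mu$. Then $\varphi_1=\varphi-\varphi_2$ has the smooth Laplacian $\gamma_1(P)+\pi_1$.

For the last assertion take $\pi_3=0$. Both $H$ and the coefficients of $\pi_2$ are bounded by $C(K+\|\varphi\|_{L^\infty}+\|\gamma(P)\|_{L^2})$, and interior estimates finish the proof.
\end{proof}

Call a function on a punctured disc \emph{tame} if $|D^i\varphi|\le C_i|x|^{-i}$ for all $i$. Let $a,b\ge0$ and $0<\eps\le1$. Suppose that $\varphi$ is tame and that $|\varphi|\le C_\delta\eps^{a-\delta}|x|^{b-\delta}$ for every $\delta>0$. Interpolation on dyadic annuli then gives
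\[
 |D^i\varphi|\le C_{i,\delta}\,\eps^{a-\delta}|x|^{b-\delta-i}\qquad\text{for all }i\ge0\text{ and }\delta>0 .
\]
We write this as $\varphi=O_*(\eps^a|x|^b)$, and we use the same notation for functions of $s$. By \Cref{prop_quad}, all the remainders to which we apply this principle are tame, uniformly under rescaling. So it suffices to estimate their size. Note also that $v\in W^{2,\infty}$ near the origin.

\begin{proof}[Proof of \Cref{thm_centre}]
\emph{Step 1: a rate of convergence.} Let $d(R)$ be the distance in $L^\infty(B_1)$ from $v_R$ to the space of quadratic forms, and let $\bar d(R)=R+\sup_{R'\le R}d(R')$. By \Cref{prop_quad}, $\bar d(R)\to0$. We claim that, for small $\eps$,
\begin{equation}\label{improve}
 \bar d(R)\le\eps\quad\Longrightarrow\quad\bar d(\eps^{1/2}R)\le\eps^{5/4}.
\end{equation}

Let $P$ be a nearest form to $v_R$. It lies in a fixed compact set of positive definite forms. Put $\varphi=v_R-P$, and work in a fixed region $\{P<s_0\}\subset B_{1/2}$. Nearest forms at consecutive dyadic scales differ by at most $C\eps$. So $|\varphi|\le C\eps|x|^2(1+|\log|x||)$, and hence $\varphi=O_*(\eps|x|^2)$.

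Let $\gamma(s)=\omega(R^2s)-\Delta P$. Then $\gamma(v_R)=\Delta\varphi$, so $\gamma=O_*(\eps)$ and
\[
 \Delta\varphi=\gamma(P)+O_*(\eps^2).
\]
The curve $\{v_R=s\}$ is a graph $P=\varrho(\xi)$ with $\varrho\asymp s$, and
\[
 \varrho=s-\varphi(\varrho,\xi)=s-\varphi(s,\xi)+O_*(\eps^2s).
\]
It encloses the area $\frac\tau{2\pi}\int\varrho\,d\xi$. This area is prescribed, and it equals $T(0)s+O(R^2s^2)$. Since $R\le\eps$,
\[
 \langle\varphi\rangle(s)=\big(1-T(0)/\tau\big)s+O_*(\eps^2s).
\]

Apply \Cref{lem_linear} with $\mu=2-\delta$ and $K=C\eps^{2-\delta}$. Because $\varphi=O(|x|^2)$, the function $\varphi_1$ and its gradient vanish at the origin. So there is a quadratic form $P'$ with
\[
 |v_R-P'|\le C\eps^{1-\delta}|x|^3+C\eps^{2-\delta}|x|^{2-\delta}.
\]
Taking $\delta=1/10$, we get $d(\eps^{1/2}R)\le C\eps^{7/5}$. The same holds with $R$ replaced by any smaller radius, which proves \eqref{improve}.

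Iterate \eqref{improve} with $\eps_{n+1}=\eps_n^{5/4}$ and $R_{n+1}=\eps_n^{1/2}R_n$. The ratio $R_n/\eps_n^2$ is constant, so $\bar d(R)\le CR^{2/5}$. Summing over dyadic scales, we find a single positive definite form $P$ with
\begin{equation}\label{rate}
 v=P+O_*(|x|^{12/5}),\qquad \omega=\Delta P+O_*(s^{1/5}).
\end{equation}

\emph{Step 2: expansions of all orders.} Suppose that, for some $\mu\ge12/5$,
\begin{equation}\label{induct}
 v=Q+\varphi,\quad \omega=\omega_1+\gamma,\qquad \varphi=O_*(|x|^\mu),\quad \gamma=O_*(s^{\mu/2-1}),
\end{equation}
where $Q$ and $\omega_1$ are polynomials. By \eqref{rate} this holds for $\mu=12/5$, and necessarily $Q=P+O(|x|^3)$. We show that it then holds for $\mu+2/5$.

We have $\omega_1(v)-\omega_1(Q)=O_*(|x|^\mu)$. By \eqref{rate}, $\gamma(v)-\gamma(P)=O_*(|x|^{\mu-2+2/5})$. Hence
\[
 \Delta\varphi=\gamma(P)+\big(\omega_1(Q)-\Delta Q\big)+O_*(|x|^{\mu-2+2/5}).
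\]
For small $s$, write the curves $\{v=s\}$ and $\{Q=s\}$ near the origin as graphs $P=\varrho_v(\xi)$ and $P=\varrho_Q(\xi)$. Here $\partial Q/\partial P=1+O(s^{1/2})$, and $\varrho_v=s+O_*(s^{6/5})$ by \eqref{rate}. Therefore
\[
 \varrho_Q-\varrho_v=\varphi(s,\xi)+O_*(s^{\mu/2+1/5}).
\]
The area enclosed by $\{v=s\}$ is smooth up to $s=0$ because it is prescribed. The area enclosed by $\{Q=s\}$ is smooth up to $s=0$ by the Morse lemma. Averaging in $\xi$, we see that $\langle\varphi\rangle$ is a polynomial plus $O_*(s^{\mu/2+1/5})$.

Apply \Cref{lem_linear} with any nonintegral exponent slightly below $\mu+2/5$, and expand $\varphi_1$ and $\gamma_1$ by Taylor's formula. This gives \eqref{induct} for $\mu+2/5$.

Thus \eqref{induct} holds for arbitrarily large $\mu$. All derivatives of $v$ and $\omega$ therefore extend continuously to the origin, and $D^2v(0)=D^2P$.
\end{proof}

Now we can prove the theorems of the introduction.

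\begin{proof}[Proof of \Cref{thm_main}]
Take $\psi=\bar\psi$. By \Cref{thm_away,thm_centre}, $\psi$ is admissible and has properties (2) and (3). By \Cref{prop_pen}, it is equimeasurable with $\psi_0$ and minimizes $E$ on $\mathcal R\cap H_0^1(\Omega)$. This set contains $\mathcal O_{\psi_0}$, and $\psi\in\mathcal O_{\psi_0}$ by \Cref{lem_normal}.
\end{proof}

\begin{proof}[Proof of \Cref{thm_period}]
By \cite{DM}, there is an area-preserving diffeomorphism $\eta$ from $\bar\Omega$ onto the closed disc of area $A$ centred at the origin. Let $h(a)=-\int_a^Ada'/b(a')$. Then $\psi_0=h(\pi|\eta|^2)$ is admissible. For the flow given by \Cref{thm_main}, \eqref{TG} shows that the streamline enclosing area $a$ has period $1/h'(a)=b(a)$.

If $b$ is constant, the flow map returns to the identity at time $b$. Flow maps of Euler solutions are geodesics of $\mathcal D_{\rm vol}(\Omega)$ \cite[Chapter I]{AK}, so this one is a closed geodesic.
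\end{proof}

\end{document}
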